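\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[section]{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\NAND}{\mathsf{NAND}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf 1}

\title{Integer Programs with Bounded Minors and Global Modular Constraints:\\
Two Nonzeros in Most Rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

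\begin{document}
\maketitle

\begin{abstract}
Integer programs with bounded subdeterminants are conjectured to be solvable in polynomial time. We prove this for programs that have at most two nonzero entries per row, apart from a constant number of rows and columns, and that are further subject to a constant number of global congruences modulo a fixed prime power. The algorithm is deterministic and the objective is an arbitrary linear function. Earlier algorithms in this setting handled either a congruence on a totally unimodular system, through submodular minimization, or bounded subdeterminants without a congruence, through graph minor theory.

The proof uses no graph minor theory. We show that, once a constant number of variables are fixed correctly, either the linear relaxation returns the optimum, or a cutting plane computation finds a cycle of determinant $\pm2$ on which the optimum can be guessed. The prime power hypothesis is used only to bound the covering number of polynomials representing $\NAND$, a measure introduced by Brakensiek, Gopi and Guruswami. For other moduli, the exponent of our running time is linear in that measure.
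\end{abstract}

\tableofcontents

\section{Introduction}

An integer matrix is \emph{totally $\Delta$-modular} if all its square submatrices have determinant at most $\Delta$ in absolute value. A central conjecture in integer programming asserts that, for each fixed $\Delta$, programs with such a constraint matrix can be solved in polynomial time. It is usually posed under the weaker hypothesis that only the maximal minors are bounded. It is known for $\Delta\le2$ \cite{AWZ17} and is open in general (see \cite{FGH26}).

Congruences are an unavoidable part of this question. Let $G$ be a finite abelian group, let $\gamma(x)=\sum_v x_v\gamma_v$ with $\gamma_v\in G$, and consider
\begin{equation}\label{eq:ip}
 \min\{c\cdot x \;:\; Ax\le b,\ \ \gamma(x)=r,\ \ x\in\Z^n\},
\end{equation}
where $A,b,c$ are integral. Suppose that $A$ is totally $\Delta$-modular. In a basis of the lattice $\ker\gamma$, the program \eqref{eq:ip} becomes an ordinary integer program whose $n\times n$ minors are at most $\Delta|G|$. The conjecture therefore predicts that every tractable class of totally $\Delta$-modular programs stays tractable when a congruence is added.

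Brakensiek, Gopi and Guruswami \cite{BGG19} studied the effect of a congruence on Boolean constraint satisfaction. They showed that it is harmless for the feasibility of 2-SAT, and that for Horn-SAT its cost is controlled by the covering number of polynomials representing $\NAND$. They asked what this means for integer programs with bounded minors. We address that question for the integer programs corresponding to weighted 2-SAT, with side constraints.

\subsection{Bounded minors and modular constraints}

Two lines of work are closest to ours.

The first adds a congruence to a totally unimodular system. N\"agele, Sudakov and Zenklusen \cite{NSZ18} minimize a submodular function, and in particular a directed cut function, under a congruence modulo a prime power. This is one of the base cases in later work on general totally unimodular systems with small moduli \cite{NSZ22,NNSZ23}.

The second allows larger minors but no congruence. Fiorini, Joret, Weltge and Yuditsky \cite{FJWY25} proved the conjecture for totally $\Delta$-modular matrices with at most two nonzeros per row. Their main case is weighted stable set in graphs with a bounded number of disjoint odd cycles, which they solve with graph minor structure theory. Aprile et al.\ \cite{AFJ25} added a constant number of rows and columns to transposed network matrices, and Kober \cite{Kob25} did so for matrices with two nonzeros per row.

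The two methods do not combine directly. The first needs the solutions to form a lattice, and odd cycles destroy this property. The second simplifies an optimal solution by persistence and uncrossing arguments, which change its residue.

\subsection{Our Results}

Call a matrix \emph{$k$-nearly two-sparse} if some $k$ or fewer rows and $k$ or fewer columns can be deleted so that each remaining row has at most two nonzero entries. We write $L$ for the bit length of the input.

\begin{theorem}[Main result]\label{thm:main}
Fix integers $\Delta\ge1$ and $k\ge0$, and a finite abelian group $G$ of prime power order. There is a deterministic polynomial time algorithm that solves \eqref{eq:ip} whenever $A$ is totally $\Delta$-modular and $k$-nearly two-sparse.
\end{theorem}

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|}
\hline
 & Minors & Extra rows and columns & Congruences\\ \hline
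Directed cuts \cite{NSZ18} & $0,\pm1$ & no & prime power\\ \hline
Two nonzeros per row \cite{FJWY25} & bounded & no & no\\ \hline
Two nonzeros in most rows \cite{Kob25} & bounded & yes & no\\ \hline
Theorem~\ref{thm:main} & bounded & yes & prime power\\ \hline
\end{tabular}
\end{center}

For example, the incidence matrix of a graph without $\kappa+1$ vertex-disjoint odd cycles is totally $2^\kappa$-modular \cite{GKS95}. In such graphs we can therefore find, in polynomial time, a maximum weight stable set whose size has a prescribed residue modulo a fixed prime power. To our knowledge this was not known even for the modulus $2$. For trivial $G$ we recover the polynomial time bounds of \cite{FJWY25,Kob25} for two nonzeros per row, although those algorithms are strongly polynomial and ours is not.

For other moduli we obtain a bound in terms of polynomial representations. Following \cite{BGG19}, a multilinear integer polynomial \emph{represents $\NAND$ modulo $M$} if its only Boolean zero modulo $M$ is the all-ones point. Its \emph{covering number} is the least number of its monomials that together involve all its variables.

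\begin{theorem}\label{thm:general}
For all $\Delta,k,M$ there are constants $M'$ and $C$ such that the following holds. Suppose we are given an integer $\pi\ge1$ that bounds the covering number of every polynomial with at most $Cn$ monomials that represents $\NAND$ modulo $M'$. Then \eqref{eq:ip} with $G=\Z/M\Z$ can be solved in time $L^{O(\pi)}$ whenever $A$ is totally $\Delta$-modular and $k$-nearly two-sparse.
\end{theorem}

It is conjectured in \cite{BGG19} that one can take $\pi=n^{o(1)}$. We do not obtain polynomial time for moduli such as $6$, and we do not settle the bounded minors conjecture for general matrices.

\subsection{Our Techniques and Connections}

After preprocessing, the variables range over intervals of constant length and all but $k$ of the linear constraints are bounds or have the form $\pm x_u\pm x_v\le b_e$. The latter constraints are the edges of a signed graph. Its \emph{unbalanced} cycles have determinant $\pm2$, so at most $\log_2\Delta$ of them are disjoint. Let $x^*$ be an optimal solution.

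\smallskip\noindent\textbf{Guessing a cycle.}
If $x^*$ has small total slack on a known unbalanced cycle, we can guess $x^*$ on that cycle and recurse on a graph with fewer disjoint unbalanced cycles. To find such a cycle, we solve the linear relaxation with the additional inequalities that every unbalanced cycle has total slack at least a large constant. These inequalities are \emph{not} valid. If $x^*$ violates one of the polynomially many that the ellipsoid method generates, we have our cycle. Otherwise we get a fractional point $x^\circ$ that has large slack on all unbalanced cycles and is no more expensive than $x^*$. This use of the ellipsoid method is akin to the round-or-cut method \cite{CFLP00}.

\smallskip\noindent\textbf{Pinning.}
Inside a vertex set without unbalanced cycles, the argument of \cite{NSZ18,BGG19} gives a few variables which, when pinned to their values in $x^*$, block every improvement supported in that set. The slacks of $x^\circ$ define a metric in which constantly many such sets cover the graph with wide overlaps. A partition of unity cuts any improving direction into pieces supported in these sets. The pieces are infeasible directions, but adding a small multiple of a truncation of $x^\circ-x^*$ repairs them. The result is a new set of pins that halves the integrality gap. It \emph{replaces} the old set, so the number of pins does not grow, and the best set of pins must have gap zero. This step is the core of the proof. Partitions of unity subordinate to such covers are standard in metric geometry; see, e.g., \cite{LS05}.

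\smallskip\noindent\textbf{Extra rows.}
We choose Lagrange multipliers for which $x^*$ has only boundedly many independent improving moves. In the pinning argument the extra rows can then be replaced by congruences. The choice uses a variant of the rooted $K_{2,t}$ obstruction of \cite{AFJ25}.

\subsection{Future directions}

\begin{itemize}
\item Does Theorem~\ref{thm:main} hold for every finite abelian group? It would suffice to prove Lemma~\ref{lem:local}, which concerns only difference constraints, with a constant in place of $\pi$.
\item Is there a substitute for the slack metric when the matrix has no underlying graph?
\item Can the algorithm be made strongly polynomial?
\end{itemize}

\subsection{Organization}

Section~\ref{sec:prelim} defines signed programs and recalls the facts we need about set systems. Section~\ref{sec:narrow} solves signed programs of constant width. Section~\ref{sec:reduction} reduces \eqref{eq:ip} to that case and proves both theorems.

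\section{Preliminaries}\label{sec:prelim}

\subsection{Signed programs}

Let $\Gamma=(V,E)$ be a loopless multigraph. Each edge $e=uv$ carries a linear form $a_e(x)=\sigma_{e,u}x_u+\sigma_{e,v}x_v$, with $\sigma_{e,u},\sigma_{e,v}\in\{\pm1\}$, and an integer $b_e$. Given integer bounds $\underline x\le\overline x$, put
\[
 P=\{x\in\R^V:\ \underline x\le x\le\overline x,\ \ a_e(x)\le b_e\text{ for all }e\in E\}.
\]
The \emph{slack} of $e$ at $x$ is $y_e(x)=b_e-a_e(x)$. The \emph{width} is $\|\overline x-\underline x\|_\infty$.

A subgraph is \emph{balanced} if its vertices have signs $s_v\in\{\pm1\}$ such that $a_e(s)=0$ for all its edges. A vertex set is balanced if it induces a balanced subgraph. Two parallel edges count as a cycle. The determinant of the coefficient matrix of a cycle is a sum of two terms $\pm1$. It is $0$ if the cycle is balanced and $\pm2$ otherwise.

A nonzero vector $h\in\{0,\pm1\}^V$ is \emph{elementary} if its support is the vertex set of a tree in $\Gamma$ all of whose edges satisfy $a_e(h)=0$. Every tree determines such a vector up to sign.

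\begin{definition}
A \emph{signed program} with parameters $(\kappa,k,\Delta,G)$ is a problem
\[
 \min\{c\cdot x:\ x\in P\cap\Z^V,\ \ Wx=\beta,\ \ \gamma(x)=r\},
\]
where $W\in\Z^{k\times V}$ and $\gamma:\Z^V\to G$ is a homomorphism, such that
\begin{enumerate}
\item[(S1)] $\Gamma$ has at most $\kappa$ vertex-disjoint unbalanced cycles, and
\item[(S2)] $\|Wh\|_\infty\le\Delta$ for every elementary vector $h$.
\end{enumerate}
The \emph{type} of an elementary vector $h$ is $(Wh,\gamma(h))$. It lies in the finite set $\cT=\{-\Delta,\dots,\Delta\}^k\times G$.
\end{definition}

We use the usual decomposition into level sets. For $z\in\Z^V$ and $j\ge1$, the $j$th \emph{level} of $z$ is the vector $z^{(j)}$ with entries $\sgn(z_v)\one[|z_v|\ge j]$. Split its support into the components formed by those edges $e$ inside the support for which $a_e(z^{(j)})=0$. The restrictions of the levels to these components are the \emph{pieces} of $z$. They are elementary and sum to $z$.

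\begin{lemma}\label{lem:pieces}
If $x$ and $x+z$ are integer points of $P$, then adding any subcollection of the pieces of $z$ to $x$ gives a point of $P$.
\end{lemma}
\begin{proof}
The map $p\mapsto\sgn(p)\one[|p|\ge j]$ is odd and nondecreasing. Hence $a_e(z^{(j)})$ is zero or has the sign of $a_e(z)$. If the ends of $e$ lie in different pieces of level $j$, then $a_e(z^{(j)})=\pm2$ and each of the two pieces contributes half. So for every piece $h$, the number $a_e(h)$ is zero or has the sign of $a_e(z)$. The same holds for each coordinate. Thus every form $a_e$ and every coordinate takes at the new point a value between its values at $x$ and $x+z$.
\end{proof}

\subsection{Intersection-closed families}

Let $H$ be a finite abelian group and let $X$ be a set whose elements have labels in $H$. The label of a subset is the sum of the labels of its elements. A family $\cF\subseteq2^X$ is \emph{isolating} if it is closed under intersection, contains $X$, and has no other member with the same label as $X$. A set $T\subseteq X$ \emph{spans} $\cF$ if $X$ is the only member containing $T$. Let $\pi_H(m)$ be the least integer such that every isolating family with $|X|\le m$ is spanned by a set of at most that size.

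The next lemma is essentially from \cite{NSZ18,BGG19}.

\begin{lemma}\label{lem:span}
\begin{enumerate}
\item If $|H|$ is a power of a prime $p$, then $\pi_H(m)<|H|$ for all $m$.
\item If $H=\Z/M\Z$ and $\pi_H(m)>\pi$, then some polynomial with at most $M(m+1)$ monomials represents $\NAND$ modulo $M$ and has covering number greater than $\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The augmentation ideal of the group algebra $\F_p[H]$ is nilpotent and has dimension $|H|-1$, so its $|H|$th power is zero. Write $[g_i]\in\F_p[H]$ for the label of $i\in X$. The label of $Y\subseteq X$ is
\[
 \prod_{i\in X}\bigl(1+([g_i]-1)\one[i\in Y]\bigr).
\]
Expand this product and take the coefficient of the label of $X$. We find that, on $\cF$, the function $\one[X\subseteq Y]$ is an $\F_p$-linear combination of functions $\one[T\subseteq Y]$ with $|T|<|H|$. Let $\overline T$ be the least member of $\cF$ containing $T$. On $\cF$ we have $\one[T\subseteq Y]=\one[\overline T\subseteq Y]$. The functions $\one[Z\subseteq Y]$ for $Z\in\cF$ are linearly independent on $\cF$ by triangularity. Hence some $\overline T$ equals $X$.

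(2) Take an isolating family that is spanned by no set of size at most $\pi$. Remove $X$ from it, and replace each element by between $1$ and $M$ copies, the number being congruent to its label. We get an intersection-closed family on $d\le Mm$ points, with no member of size $d$ modulo $M$, in which any $\pi$ points lie in a common member. This is called an $(M,\pi,d)$-system. It is shown in \cite[Section~3.3]{BGG19} that such a system gives a polynomial representing $\NAND$ modulo $M$ whose covering number exceeds $\pi$ and whose coefficients have absolute sum at most $d+M-1$.
\end{proof}

\section{Signed programs of constant width}\label{sec:narrow}

Fix $\kappa,k,\Delta,G$ and an integer $R\ge1$. Implicit constants may depend on them. We write $n=|V|$.

\begin{proposition}\label{prop:narrow}
There is a constant $B=B(k,\Delta,G,R)$ with the following property. Let $q_1,\dots,q_k>B$ be integers and let $H=G\times\prod_i\Z/q_i\Z$. Given an integer $\pi\ge\max\{1,\pi_H(Rn)\}$, a signed program of width at most $R$ can be solved in time $L^{O(\pi)}$.
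\end{proposition}

We make two normalizations. First, if $b_e$ exceeds the maximum of $a_e$ on the box $[\underline x,\overline x]$, we lower it to that maximum. Then
\begin{equation}\label{eq:short}
 0\le y_e(x)\le2R\qquad\text{for all }x\in P,\ e\in E .
\end{equation}
Second, for $S\subseteq V$ and $\xi\in\Z^S$ let
\[
 Q(S,\xi)=\{x\in P:\ Wx=\beta,\ x_S=\xi\}.
\]
We replace $c$ by $\Lambda^nc+(\Lambda^{n-1},\dots,\Lambda,1)$ for a large integer $\Lambda$ of polynomial bit length. By the usual bound on the bit length of vertices, each nonempty $Q(S,\xi)$ then has a unique minimizer, and an optimal integer solution for the new objective is optimal for the old one.

\subsection{Algorithm}

Set
\[
 N=4\kappa+1,\quad t=2N\pi,\quad D=16NR,\quad \rho=D+6Rt+3R,\quad K=8\rho+4R+1 .
\]
Both $t$ and $K$ are $O(\pi)$. Call $x\in P$ \emph{loose} if
\begin{equation}\label{eq:loose}
 \sum_{e\in C}y_e(x)\ge K\qquad\text{for every unbalanced cycle }C .
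\end{equation}
These inequalities can be separated over $P$ in polynomial time. Indeed, form the graph on $V\times\{\pm1\}$ in which each $e=uv$ joins $(u,s)$ to $(v,-\sigma_{e,u}\sigma_{e,v}s)$ with length $y_e(x)$. Take a shortest path from $(v,1)$ to $(v,-1)$, minimized over $v$. It projects to a closed walk that contains a shortest unbalanced cycle.

Linear optimization over a rational polyhedron reduces to separation in oracle-polynomial time \cite[Theorem~6.4.9]{GLS88}. So we can minimize $c$ over the loose points of $Q(S,\xi)$, or find that there are none, in polynomial time.

\begin{algorithm}[H]
\caption{Algorithm for signed programs of width at most $R$}\label{alg:main}
\begin{itemize}
\item Input: a signed program, normalized as above.
\item Output: an optimal solution, or NO-SOLUTION.
\item Method: for each $S\subseteq V$ with $|S|\le t$ and each $\xi\in\Z^S$ within the bounds:
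\begin{enumerate}
\item Minimize $c$ over $Q(S,\xi)$. Record the minimizer if it is a solution of the program.
\item Minimize $c$ over the loose points of $Q(S,\xi)$. List the cycles that the separation oracle returns during this computation.
\item For each listed cycle $C$ and each $w\in\Z_{\ge0}^{E(C)}$ with sum less than $K$, solve the nonsingular system $y_e(x)=w_e$, $e\in C$, for the variables in $V(C)$. If the result is integral and satisfies the bounds and the edges inside $V(C)$, substitute it, solve the remaining program recursively, and record the solution found, if any.
\end{enumerate}
Return the cheapest recorded solution, or NO-SOLUTION if there is none.
\end{itemize}
\end{algorithm}

Correctness rests on the following statement, which is proved in Sections~\ref{sec:mult}--\ref{sec:glue}.

\begin{proposition}\label{prop:key}
Let $x^*$ be an optimal solution. There is a set $S$ with $|S|\le t$ such that one of the following holds.
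\begin{enumerate}
\item[(a)] The point $x^*$ minimizes $c$ over $Q(S,x^*_S)$.
\item[(b)] Every loose point $x$ of $Q(S,x^*_S)$ has $c\cdot x>c\cdot x^*$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:narrow}]
Substituting values for $V(C)$ turns the edges leaving $V(C)$ into bounds. The remaining program satisfies (S2), and it satisfies (S1) with $\kappa-1$. So the recursion has depth at most $\kappa$. Each call considers at most $(n(R+1)+1)^t$ pairs $(S,\xi)$, polynomially many cycles for each pair, and at most $(n+1)^K$ vectors $w$ for each cycle. The total time is $L^{O(\pi)}$.

Only solutions are recorded, so it remains to show that an optimal one is recorded when the program is feasible. We use induction on $\kappa$. Take $x^*$ and $S$ as in Proposition~\ref{prop:key}, and let $\xi=x^*_S$. In case (a), step~1 records $x^*$ because the minimizer is unique.

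In case (b), let $Q'$ be the part of $Q(S,\xi)$ that satisfies \eqref{eq:loose} for the listed cycles. Every oracle answer in step~2 is also a correct answer for $Q'$. The outcome of step~2 is therefore correct for $Q'$, so $Q'$ is empty or its minimum exceeds $c\cdot x^*$. Thus $x^*\notin Q'$, and some listed cycle has total slack less than $K$ at $x^*$. One branch of step~3 substitutes the values of $x^*$ on this cycle. By induction, that branch returns an optimal solution.
\end{proof}

For the rest of this section we fix an optimal solution $x^*$.

\subsection{Multipliers for the extra rows}\label{sec:mult}

Two vertex sets \emph{touch} if they intersect or are joined by an edge. For vectors, this refers to their supports. A family of vectors is \emph{scattered} if no two of them touch. A \emph{move} is an elementary vector $h$ with $x^*+h\in P$. Adding a scattered family of moves to $x^*$ gives a point of $P$, since each edge and each bound is affected by at most one of them.

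\begin{lemma}\label{lem:k2t}
Let $Y_1,Y_2$ be disjoint connected vertex sets. Let $h_1,\dots,h_m$ be elementary vectors with disjoint supports, each touching both $Y_1$ and $Y_2$, and each with $Wh_i\ne0$. Then $m\le6k\Delta+1$.
\end{lemma}
\begin{proof}
Write $h\setminus Y$ for the vector obtained from $h$ by setting the coordinates in $Y$ to zero. We claim that if a connected set $Y$ touches all the $h_i$, then $W(h_i\setminus Y)\ne0$ for at most $2k\Delta$ indices $i$.

Delete $Y$ from the trees that define the $h_i$. This splits the vectors $h_i\setminus Y$ into elementary vectors $f_1,f_2,\dots$ whose supports are disjoint, avoid $Y$, and are each joined to $Y$ by an edge. Let $f_0$ be an elementary vector with support $Y$. Attaching the tree of each $f_j$ to that of $f_0$ by one edge, we get signs $\varepsilon_j$ such that $f_0+\sum_{j\in J}\varepsilon_jf_j$ is elementary for every $J$. For a row $w$ of $W$, apply (S2) with $J=\{j:\varepsilon_jw\cdot f_j>0\}$ and with its complement. Subtracting gives $\sum_{j\ge1}|w\cdot f_j|\le2\Delta$. The terms are integers, so the claim follows.

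Apply the claim to $Y_1$, to $Y_2$, and to the connected set $Y_3=Y_1\cup Y_2\cup\operatorname{supp}(h_1)$. For $i\ge2$ we have $h_i=(h_i\setminus Y_1)+(h_i\setminus Y_2)-(h_i\setminus Y_3)$. Hence $m-1\le6k\Delta$.
\end{proof}

\begin{lemma}\label{lem:mult}
There are a constant $B_0=B_0(k,\Delta,G)$ and a vector $\mu\in\R^k$ such that, with $c'=c+W^{\mathsf T}\mu$, every scattered family of moves $h$ with $c'\cdot h<0$ has at most $B_0$ members.
\end{lemma}
\begin{proof}
Write a type as $\tau=(\omega_\tau,\alpha_\tau)$. For each extreme ray of the cone $\{\nu\in\R_{\ge0}^\cT:\sum_\tau\nu_\tau\omega_\tau=0\}$, fix an integer generator whose entries are divisible by $|G|$. Let $m_0$ bound the $\ell_1$ norms of these generators, and let $m\ge m_0$ be a large constant.

Call $\tau$ \emph{frequent} if there is a scattered family of $m$ moves of type $\tau$. For such $\tau$, choose a family $\cF_\tau$ of this kind that minimizes $\theta_\tau=\max_{h\in\cF_\tau}c\cdot h$. We claim that some $\mu$ satisfies
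\begin{equation}\label{eq:mu}
 \theta_\tau+\mu\cdot\omega_\tau\ge0\qquad\text{for all frequent }\tau .
\end{equation}
This proves the lemma with $B_0=m|\cT|$, because $m$ scattered moves of one type $\tau$, all with $c'\cdot h<0$, would contradict \eqref{eq:mu}.

Suppose \eqref{eq:mu} has no solution. By Farkas' lemma, the cone contains a vector $\nu$ supported on frequent types with $\sum_\tau\nu_\tau\theta_\tau<0$. We may take $\nu$ to be one of the fixed generators. For each $\tau$ in its support, choose $\nu_\tau$ distinct members of $\cF_\tau$ uniformly at random, independently for different $\tau$.

The chosen moves are scattered with positive probability. If $\nu$ is supported on one type, this is clear. Otherwise extremality implies that $\omega_\tau\ne0$ for all types in the support. For two such types $\tau\ne\tau'$, Lemma~\ref{lem:k2t} shows that any two members of $\cF_\tau$ are both touched by at most $6k\Delta+1$ members of $\cF_{\tau'}$. Counting paths of length two and applying Cauchy--Schwarz, only $O(m^{3/2})$ of the $m^2$ pairs in $\cF_\tau\times\cF_{\tau'}$ touch. So the probability that two chosen moves touch is $O(m_0^2m^{-1/2})$, which is less than $1$ for large $m$.

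The sum $z$ of a scattered choice satisfies $x^*+z\in P$, $Wz=0$, $\gamma(z)=0$ and $c\cdot z\le\sum_\tau\nu_\tau\theta_\tau<0$. This contradicts the optimality of $x^*$.
\end{proof}

Fix this $c'$; the algorithm does not need to know it. The functions $c\cdot x$ and $c'\cdot x$ differ by a constant on $\{Wx=\beta\}$. We take $B=\Delta RB_0$ in Proposition~\ref{prop:narrow}.

\subsection{Pinning inside a balanced set}\label{sec:local}

Call $z\in\R^V$ a \emph{feasible direction} if $x^*+\varepsilon z\in P$ for small $\varepsilon>0$. This means that $a_e(z)\le0$ whenever $y_e(x^*)=0$, and that $z$ respects the bounds that are tight at $x^*$.

\begin{lemma}\label{lem:local}
Every balanced set $U$ has a subset $S_U$ of size at most $2\pi$ such that $c'\cdot z\ge0$ for every feasible direction $z$ supported in $U\setminus S_U$.
\end{lemma}
\begin{proof}
Let $s\in\{\pm1\}^U$ witness that $U$ is balanced. For $\delta\in\R^U$, write $s\delta$ for the coordinatewise product, extended by zero to $V$. If $e=uv$ lies inside $U$, then $a_e(s\delta)=\pm(\delta_u-\delta_v)$. If only $u$ lies in $U$, then $a_e(s\delta)=\pm\delta_u$. Hence
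\[
 \cL=\{\delta\in\Z_{\ge0}^U:\ x^*+s\delta\in P\}
\]
is closed under coordinatewise maximum $\vee$ and minimum $\wedge$. Put $f(\delta)=c'\cdot s\delta$. Call $\delta\in\cL$ \emph{closed} if $f(\zeta)>f(\delta)$ for all $\zeta\in\cL$ with $\zeta\le\delta$ and $\zeta\ne\delta$. The zero vector is closed.

\emph{The maximum of two closed vectors is closed.} Let $\delta,\delta'$ be closed, and let $\zeta\in\cL$ satisfy $\zeta\le\delta\vee\delta'$. Then
\[
 f(\zeta\vee\delta)=f(\zeta)+f(\delta)-f(\zeta\wedge\delta)\le f(\zeta),
\]
with equality only if $\delta\le\zeta$. Likewise $f(\delta\vee\delta')=f(\zeta\vee\delta\vee\delta')\le f(\zeta\vee\delta)$, with equality only if $\delta'\le\zeta\vee\delta$. Equality in both places forces $\zeta=\delta\vee\delta'$.

\emph{A nonzero closed vector has a nonzero label.} Define the label of $\delta$ to be the image of $(\gamma(s\delta),W(s\delta))$ in $H$. Let $\delta\ne0$ be closed. The vector $s\delta$ has at most $R$ nonzero levels. Every edge inside the support of a level vanishes on that level, so the pieces of one level are scattered. By Lemma~\ref{lem:pieces}, each piece $h$ is a move, and removing it from $s\delta$ gives a smaller member of $\cL$. So $c'\cdot h<0$. Lemma~\ref{lem:mult} and (S2) now give $\|W(s\delta)\|_\infty\le\Delta RB_0=B$. If the label were zero, then $W(s\delta)=0$, since $q_i>B$ for all $i$. So $x^*+s\delta$ would be a solution with $c\cdot s\delta=f(\delta)<f(0)=0$, which is impossible.

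Let $X=U\times\{1,\dots,R\}$, and give $(v,j)$ the label of the $v$th unit vector. Associate with $\delta$ the set $\{(v,j):j>\delta_v\}$. Its complement has the label of $\delta$, and maxima correspond to intersections. By the two facts above, the closed vectors give an isolating family. Take a spanning set of size at most $\pi$, and let $S^+$ be its projection to $U$. The only closed vector vanishing on $S^+$ is $0$. Among the members of $\cL$ that vanish on $S^+$, a minimal minimizer of $f$ is closed. Therefore
\begin{equation}\label{eq:pinned}
 f(\delta)\ge0\qquad\text{for all }\delta\in\cL\text{ vanishing on }S^+ .
\end{equation}
Define $S^-$ in the same way from $-s$, and put $S_U=S^+\cup S^-$.

Let $z$ be a feasible direction supported in $U\setminus S_U$. For $\theta>0$ let $\delta^\theta_v=\one[s_vz_v>\theta]$. By the formulas for $a_e(s\delta)$, we have $a_e(s\delta^\theta)\le1$, and equality implies $a_e(z)>0$. In that case $y_e(x^*)$ is positive, hence at least $1$. The bounds are checked in the same way, so $\delta^\theta\in\cL$. By \eqref{eq:pinned}, $c'\cdot s\delta^\theta\ge0$. The same holds with $-s$ in place of $s$. Integrating both inequalities over $\theta>0$ and adding gives $c'\cdot z\ge0$.
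\end{proof}

\subsection{Covering the graph by balanced sets}\label{sec:cover}

Given nonnegative edge lengths, let $\dist$ be the shortest path distance, which may be infinite. Write $U^{+\rho}=\{v:\dist(v,U)\le\rho\}$.

\begin{lemma}\label{lem:cover}
Suppose that $\Gamma$ satisfies (S1), that each edge has length at most $2R$, and that each unbalanced cycle has length at least $K$. Then $V$ is the union of $4\kappa+1$ possibly empty sets $U_j$ such that each $U_j^{+\rho}$ is balanced.
\end{lemma}
\begin{proof}
We use induction on $\kappa$, keeping $\rho$ and $K$ fixed. If there is no unbalanced cycle, take $U_1=V$. Otherwise let $C$ be a shortest unbalanced cycle and let $\ell\ge K$ be its length. Choose at most four vertices of $C$ such that every vertex of $C$ is within distance $\ell/4$ of one of them. The balls of radius $\ell/4+\rho$ around these vertices cover $V(C)^{+\rho}$. They are our first sets.

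The $\rho$-neighborhood of each of them lies in a ball of radius $\ell/4+2\rho$. With respect to a shortest path tree of that ball, every fundamental cycle of the induced subgraph has length at most $\ell/2+4\rho+2R<\ell$. These cycles are therefore balanced, and so is the ball.

The graph $\Gamma-V(C)$ satisfies the hypotheses with $\kappa-1$. Take the sets given by induction and remove $V(C)^{+\rho}$ from each. A path of length at most $\rho$ that starts in one of the reduced sets avoids $C$. So the $\rho$-neighborhoods of these sets in $\Gamma$ are balanced.
\end{proof}

\subsection{Pinning the whole graph}\label{sec:glue}

For $S\subseteq V$ define
\[
 P_S=\{x\in P:x_S=x^*_S\},\qquad \gap(S)=c'\cdot x^*-\min_{x\in P_S}c'\cdot x\ \ge0 .
\]
The bound on $|S'|$ in the next lemma does not depend on $|S|$.

\begin{lemma}\label{lem:halve}
Suppose that $P_S$ contains a loose point $x^\circ$ with $c'\cdot x^\circ\le c'\cdot x^*$. Then there is a set $S'$ with $|S'|\le t$ and $\gap(S')\le\gap(S)/2$.
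\end{lemma}
\begin{proof}
Give each edge the length $\ell_e=y_e(x^\circ)$. By \eqref{eq:short} and \eqref{eq:loose}, Lemma~\ref{lem:cover} applies and gives sets $U_1,\dots,U_N$. Let $S'$ be the union of the sets that Lemma~\ref{lem:local} provides for $U_1^{+\rho},\dots,U_N^{+\rho}$. Then $|S'|\le2N\pi=t$.

Let $x^*+z$ minimize $c'$ over $P_{S'}$, and put $d=x^\circ-x^*$. Both $z$ and $d$ are feasible directions with $\ell_\infty$ norm at most $R$. We must show that $c'\cdot z\ge-\gap(S)/2$.

\medskip\noindent\textbf{Step 1: a partition of unity.}
Call an edge \emph{near} if one of its ends is at distance less than $R$ from $S'$. Let $\dist'$ be the distance obtained by giving the near edges length zero. Then
\begin{equation}\label{eq:dist}
 \dist(u,v)\le\dist'(u,v)+6Rt .
\end{equation}
To see this, follow a $\dist'$-shortest path from $u$ to $v$. Both ends of a near edge are within distance $3R$ of a common vertex of $S'$. On reaching such an edge, jump to the last vertex of the path that is within $3R$ of this vertex of $S'$. Each jump has length at most $6R$, and each vertex of $S'$ causes at most one jump.

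Define
\[
 \psi_j(v)=\max\{0,\,1-\dist'(v,U_j)/D\},\qquad
 \varphi_j=\max_{i\le j}\psi_i-\max_{i<j}\psi_i ,
\]
where an empty maximum is $0$. Then $0\le\varphi_j\le\psi_j$. Since the $U_j$ cover $V$, we have $\sum_j\varphi_j=1$. For each edge $e=uv$,
\begin{equation}\label{eq:lip}
 |\varphi_j(u)-\varphi_j(v)|\le2\ell_e/D,
 \qquad\text{and }\varphi_j(u)=\varphi_j(v)\text{ if $e$ is near.}
\end{equation}

\medskip\noindent\textbf{Step 2: truncations of $d$.}
Define
\[
 \eta_j(v)=\min\Bigl\{R,\ \max\bigl\{0,\ \dist(v,U_j)-(\rho-R),\ R-\dist(v,S')\bigr\}\Bigr\}.
\]
This function changes by at most $\ell_e$ along an edge $e$. It equals $R$ on $S'$ and outside $U_j^{+\rho}$. Moreover, for each edge $e=uv$,
\begin{equation}\label{eq:flat}
 \varphi_j(u)\ne\varphi_j(v)\quad\Longrightarrow\quad\eta_j(u)=\eta_j(v)=0 .
\end{equation}
Indeed, such an edge is not near, and $\psi_j>0$ at one of its ends. By \eqref{eq:dist} and \eqref{eq:short}, both ends are then within distance $D+6Rt+2R=\rho-R$ of $U_j$.

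For $p\in\R$ and $\eta\ge0$, let $\sh(p,\eta)$ be the median of $p-\eta$, $0$ and $p+\eta$. This function is odd in $p$, is $1$-Lipschitz in each argument, and takes a value between $0$ and $p$. Put
\[
 d^j_v=\sh(d_v,\eta_j(v)).
\]
Then $d^j$ is supported in $U_j^{+\rho}\setminus S'$. We claim that $d^j$ is a feasible direction and that
\begin{equation}\label{eq:cost}
 c'\cdot d^j\le4\gap(S).
\end{equation}

Fix an edge $e=uv$, and write $p=\sigma_{e,u}d_u$ and $q=\sigma_{e,v}d_v$. Then
\[
 p+q=y_e(x^*)-\ell_e,\qquad a_e(d^j)=\sh(p,\eta_j(u))-\sh(-q,\eta_j(v)).
\]
If $y_e(x^*)=0$, then $-q=p+\ell_e$. Hence $p\pm\eta_j(u)\le-q\pm\eta_j(v)$ for each choice of sign, and $a_e(d^j)\le0$ because the median is monotone. The tight bounds are respected because $d^j_v$ lies between $0$ and $d_v$. So $d^j$ is a feasible direction.

Let $\bar x=(x^*+x^\circ)/2$. For every edge $e$, the Lipschitz property gives
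\[
 |a_e(d^j)|\le|y_e(x^*)-\ell_e|+\ell_e\le2\bigl(y_e(x^*)+\ell_e\bigr)=4y_e(\bar x).
\]
Also, each coordinate of $\bar x-d^j/4$ lies between the corresponding coordinates of $x^*$ and $x^\circ$. Therefore $\bar x-d^j/4\in P_S$, and
\[
 c'\cdot x^*-\gap(S)\le c'\cdot\bar x-\tfrac14c'\cdot d^j\le c'\cdot x^*-\tfrac14c'\cdot d^j .
\]
This proves \eqref{eq:cost}.

\medskip\noindent\textbf{Step 3: cutting up $z$.}
Put
\[
 z^j=\varphi_jz+\frac{2R}{D}\,d^j ,
\]
where the first product is coordinatewise. This vector is supported in $U_j^{+\rho}\setminus S'$, by \eqref{eq:dist} and because $z$ vanishes on $S'$. We check that it is a feasible direction. The tight bounds are respected since $\varphi_j\ge0$. Let $e=uv$ have $y_e(x^*)=0$. Since $a_e(z)\le0$,
\[
 a_e(\varphi_jz)=\varphi_j(u)a_e(z)+\bigl(\varphi_j(v)-\varphi_j(u)\bigr)\sigma_{e,v}z_v\le R\,|\varphi_j(u)-\varphi_j(v)| .
\]
If $\varphi_j(u)=\varphi_j(v)$, this gives $a_e(z^j)\le0$, as $a_e(d^j)\le0$. Otherwise \eqref{eq:flat} gives $a_e(d^j)=a_e(d)=-\ell_e$, and $a_e(z^j)\le0$ follows from \eqref{eq:lip}.

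By Lemma~\ref{lem:local}, $c'\cdot z^j\ge0$ for every $j$. Summing over $j$ and using \eqref{eq:cost},
\[
 c'\cdot z\ \ge\ -\frac{2R}{D}\sum_{j=1}^Nc'\cdot d^j\ \ge\ -\frac{8NR}{D}\gap(S)\ =\ -\frac12\gap(S).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Choose $S$ to minimize $\gap(S)$ among sets of size at most $t$. Suppose that (b) fails, so $Q(S,x^*_S)$ contains a loose point $x^\circ$ with $c\cdot x^\circ\le c\cdot x^*$. Since $Wx^\circ=Wx^*$, we also have $c'\cdot x^\circ\le c'\cdot x^*$. Lemma~\ref{lem:halve} and the choice of $S$ give $\gap(S)\le\gap(S)/2$, so $\gap(S)=0$. Thus $x^*$ minimizes $c'$ over $P_S$. It therefore minimizes $c$ over $P_S\cap\{Wx=\beta\}=Q(S,x^*_S)$, which is (a).
\end{proof}

\section{Programs with bounded minors}\label{sec:reduction}

Let $A$ be totally $\Delta$-modular and $k$-nearly two-sparse. The exceptional rows and columns can be found by enumeration. The reductions in this section are of a standard kind. They follow the proximity argument of \cite{CGST86}, the removal of large coefficients in \cite{FJWY25}, and augmentation as in \cite{HOW11}.

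\subsection{Preprocessing}

\noindent\textbf{Bounding the variables.}
Solve the relaxation $\min\{c\cdot x:Ax\le b\}$. If it is infeasible, so is \eqref{eq:ip}. If it is unbounded, it has an improving integer ray in $\ker\gamma$. In that case \eqref{eq:ip} is infeasible or unbounded, and we decide which by solving it with $c=0$. So assume that the relaxation has an optimum $\hat x$.

Let $x$ be a solution of \eqref{eq:ip}. Consider the cone of vectors on which each row of $A$, and each coordinate, is zero or has the same sign as on $x-\hat x$. By Cramer's rule, it is generated by integer vectors of $\ell_\infty$ norm at most $\Delta$. By Carath\'eodory's theorem, $x-\hat x=\sum_{i\le n}\lambda_iz_i$ for such vectors $z_i$ and $\lambda_i\ge0$. Put $z=\sum_i|G|\lfloor\lambda_i/|G|\rfloor z_i$. Both $\hat x+z$ and $x-z$ satisfy the inequalities. Hence $c\cdot z\ge0$, and $x-z$ is a solution that is no more expensive than $x$. It lies within $n\Delta|G|$ of $\hat x$ in each coordinate. We may therefore restrict each variable to a known interval of length $O(n)$.

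\smallskip\noindent\textbf{Removing columns.}
Mark the exceptional columns. While some nonexceptional row has an entry of absolute value at least $2$ in an unmarked column, mark the at most two unmarked columns in which that row is nonzero. The large entries found in $m$ rounds form the diagonal of a triangular submatrix, so $2^m\le\Delta$. Thus at most $k+2\log_2\Delta$ columns are marked. We enumerate the values of the marked variables and treat each of the polynomially many choices separately.

Each nonexceptional row is now a constant condition, a bound, or an edge. The exceptional rows, padded with zero rows if necessary, form a matrix $W$ with $k$ rows. Disjoint unbalanced cycles give a block diagonal submatrix of $A$ whose blocks have determinant $\pm2$. So (S1) holds with $\kappa=\lfloor\log_2\Delta\rfloor$. For an elementary vector $h$, take the rows of its tree and a row $w$ of $W$, restricted to the support of $h$. This square submatrix has determinant $\pm w\cdot h$, so (S2) holds.

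\smallskip\noindent\textbf{Finding a starting point.}
Consider an exceptional inequality $w\cdot x\le\beta_i$. We may assume that $\beta_i$ lies in the range of $w\cdot x$ on the box, since otherwise the inequality is unsatisfiable or $\beta_i$ can be lowered. Replace it by $w\cdot x+z_i^+-z_i^-=\beta_i$, where $z_i^+$ and $z_i^-$ are new variables that lie between $0$ and the length of this range and have label $0$. For each $g\in G$, also add a $0/1$ variable with label $g$. Give the $z_i^+$ cost zero. Give the other new variables a cost larger than the variation of $c\cdot x$ on the box. An optimal solution then uses one of these expensive variables only if the program was infeasible.

The new variables are isolated vertices of $\Gamma$, so (S1) and (S2) still hold. We now have a signed program with $O(n)$ variables and width $n^{O(1)}$. Every integer point that satisfies the old bounds and the edges extends to a solution. Such a point can be found, or shown not to exist, by 2-SAT on the Boolean variables $\one[x_v\ge j]$: an edge is the conjunction over $j$ of the implications $\sigma_{e,u}x_u\ge j\Rightarrow\sigma_{e,v}x_v\le b_e-j$.

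\subsection{Reducing the width}

\begin{lemma}\label{lem:augment}
There is a constant $R_0=R_0(k,\Delta,G)\ge1$ such that the following holds. If $x$ is a nonoptimal solution of a signed program and $x^*$ is an optimal one, then some solution $x'$ satisfies
\[
 \|x'-x\|_\infty\le R_0\qquad\text{and}\qquad c\cdot(x-x')\ge\frac{c\cdot(x-x^*)}{\|x-x^*\|_1}.
\]
\end{lemma}
\begin{proof}
By Dickson's lemma, there are finitely many minimal nonempty multisets of types that sum to zero in $\Z^k\times G$. Let $R_0$ be the largest size of one. The types of the pieces of $x^*-x$ sum to zero. So the pieces can be partitioned into groups of size at most $R_0$, each with total type zero. There are at most $\|x-x^*\|_1$ groups. By Lemma~\ref{lem:pieces}, adding any one group to $x$ gives a solution. Take the group of least cost.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general}]
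For each choice of the marked variables, begin at the starting point. Repeatedly replace the current solution by the best solution within $\ell_\infty$ distance $R_0$, until there is no improvement. By Lemma~\ref{lem:augment}, each step multiplies the difference from the optimal value by at most $1-n^{-O(1)}$. This difference is an integer of polynomial bit length, so polynomially many steps reach the optimum. Each step is a signed program of width at most $R=2R_0$, to which Proposition~\ref{prop:narrow} applies.

If $|G|$ is a power of $p$, let each $q_i$ be the least power of $p$ greater than $B$. By Lemma~\ref{lem:span}(1) we may take the constant $\pi=|H|$. This proves Theorem~\ref{thm:main}.

If $G=\Z/M\Z$, let $q_1,\dots,q_k$ be distinct primes greater than $B$ and $M$. Then $H$ is cyclic of order $M'=Mq_1\cdots q_k$. For a suitable constant $C$, Lemma~\ref{lem:span}(2) shows that the given $\pi$ satisfies the hypothesis of Proposition~\ref{prop:narrow}. This proves Theorem~\ref{thm:general}.
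\end{proof}

\begin{thebibliography}{NNSZ23}

\bibitem[AFJ$^+$25]{AFJ25}
M.~Aprile, S.~Fiorini, G.~Joret, S.~Kober, M.~T. Seweryn, S.~Weltge, and Y.~Yuditsky.
Integer programs with nearly totally unimodular matrices: the cographic case.
In \emph{SODA}, 2025.

\bibitem[AWZ17]{AWZ17}
S.~Artmann, R.~Weismantel, and R.~Zenklusen.
A strongly polynomial algorithm for bimodular integer linear programming.
In \emph{STOC}, 2017.

\bibitem[BGG19]{BGG19}
J.~Brakensiek, S.~Gopi, and V.~Guruswami.
CSPs with global modular constraints: algorithms and hardness via polynomial representations.
In \emph{STOC}, 2019. Section numbers refer to the arXiv version.

\bibitem[CFLP00]{CFLP00}
R.~D. Carr, L.~K. Fleischer, V.~J. Leung, and C.~A. Phillips.
Strengthening integrality gaps for capacitated network design and covering problems.
In \emph{SODA}, 2000.

\bibitem[CGST86]{CGST86}
W.~Cook, A.~M.~H. Gerards, A.~Schrijver, and \'E.~Tardos.
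Sensitivity theorems in integer linear programming.
\emph{Mathematical Programming}, 34, 1986.

\bibitem[FGH$^+$26]{FGH26}
S.~Fiorini, J.~P. Gollin, T.~Huynh, S.~Keil, O.~Kwon, S.~Oum, R.~Sharma, and S.~Weltge.
Combinatorial optimization with bounded subdeterminants.
arXiv:2611.13065, 2026.

\bibitem[FJWY25]{FJWY25}
S.~Fiorini, G.~Joret, S.~Weltge, and Y.~Yuditsky.
Integer programs with bounded subdeterminants and two nonzeros per row.
\emph{Journal of the ACM}, 72(1), 2025.

\bibitem[GKS95]{GKS95}
J.~W. Grossman, D.~M. Kulkarni, and I.~E. Schochetman.
On the minors of an incidence matrix and its Smith normal form.
\emph{Linear Algebra and its Applications}, 218, 1995.

\bibitem[GLS88]{GLS88}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}.
Springer, 1988.

\bibitem[HOW11]{HOW11}
R.~Hemmecke, S.~Onn, and R.~Weismantel.
A polynomial oracle-time algorithm for convex integer minimization.
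\emph{Mathematical Programming}, 126, 2011.

\bibitem[Kob25]{Kob25}
S.~Kober.
Totally $\Delta$-modular IPs with two non-zeros in most rows.
In \emph{IPCO}, 2025.

\bibitem[LS05]{LS05}
U.~Lang and T.~Schlichenmaier.
Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions.
\emph{International Mathematics Research Notices}, 2005.

\bibitem[NNSZ23]{NNSZ23}
M.~N\"agele, C.~N\"obel, R.~Santiago, and R.~Zenklusen.
Advances on strictly $\Delta$-modular IPs.
In \emph{IPCO}, 2023.

\bibitem[NSZ18]{NSZ18}
M.~N\"agele, B.~Sudakov, and R.~Zenklusen.
Submodular minimization under congruency constraints.
In \emph{SODA}, 2018.

\bibitem[NSZ22]{NSZ22}
M.~N\"agele, R.~Santiago, and R.~Zenklusen.
Congruency-constrained TU problems beyond the bimodular case.
In \emph{SODA}, 2022.

\end{thebibliography}
\end{document}
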